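\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{result}{Result}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Ex}{\operatorname{\mathbf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vals}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Truthful-in-Expectation Auctions are Less Efficient\\ than Simultaneous Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Selling $m$ items by simultaneous first-price auctions is not truthful, but with fractionally subadditive (XOS) bidders every equilibrium obtains a $1-1/e$ fraction of the optimal welfare. We prove that no truthful mechanism with subexponential communication matches this guarantee, even if it is randomized and only truthful in expectation. With fifty or more XOS bidders, such a mechanism needs $2^{\Omega(m)}$ bits to guarantee $3/5$ of the optimum. For every fixed number $n\ge2$ of bidders, the best truthful ratio is strictly below the ratio $1-(1-1/n)^n$ of polynomial-communication algorithms. To our knowledge, this is the first communication separation between truthful-in-expectation mechanisms and algorithms for combinatorial auctions. The earlier separation of \citet{AKSW20} concerns two bidders and applies to neither truthfulness in expectation nor expected welfare.
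\end{abstract}

\section{Introduction}
\label{sec:intro}

A seller who wants to allocate $m$ items efficiently among $n$ bidders can handle incentives in two ways. She can design a truthful mechanism, or she can run a simple auction and let the bidders find an equilibrium. The second approach has been very successful for complement-free valuations. \citet{FFGL13} showed that selling the items in separate first-price auctions yields half of the optimal welfare at every Bayes-Nash equilibrium, provided that valuations are subadditive and independent. For XOS valuations the fraction is $1-1/e$ \citep{ST13}. Both numbers equal the best ratios attainable with polynomial communication when incentives are ignored altogether \citep{Feige09,DNS10}.

The case for simple auctions rests in part on the belief that truthfulness is expensive. That belief has been hard to justify. The VCG mechanism is truthful and optimal, so any obstacle must come from limited resources, and it must not apply to algorithms. The standard resource is communication. A communication lower bound covers demand queries and every other way of consulting the bidders, however much computation is allowed. The question is therefore the following.

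\begin{quote}
Can a truthful mechanism with polynomial communication guarantee as much welfare as a simultaneous auction guarantees at equilibrium?
\end{quote}

\paragraph{Truthfulness in Expectation.}
A negative answer should cover every mechanism in which a risk-neutral bidder does best by telling the truth. These are the \emph{truthful-in-expectation} mechanisms. They can be strictly more powerful than distributions over deterministic truthful mechanisms \citep{DD09}. They match the best algorithms for general valuations, up to a constant factor \citep{LS11}, and they attain $1-1/e$ for sums of matroid rank functions \citep{DRY11}. Lower bounds against them are known for value queries \citep{DV11} and for polynomial-time computation \citep{DV12}, but those bounds do not apply once bidders can answer demand queries. In the communication model, we know of no earlier result that prevents them from matching the best algorithm for XOS bidders.

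We prove that they cannot. Write
\[
 q_n=\Bigl(1-\frac1n\Bigr)^n
 \qquad\text{and}\qquad
 \alpha_n=\frac{2-q_n}{2+2q_n}.
\]
Algorithms with polynomial communication achieve the ratio $1-q_n$ for $n$ XOS bidders \citep{DS06,Feige09}. Since $0<q_n<1/2$, we have $\alpha_n<1-q_n$.

\begin{result}[\bf Truthfulness in expectation is costly.]
For every $n\ge2$ and $\eps>0$, a truthful-in-expectation mechanism that guarantees an $\alpha_n+\eps$ fraction of the optimal welfare for $n$ XOS bidders needs $2^{\Omega(m)}$ bits of communication.
\end{result}

For example, $\alpha_2=7/10$, while algorithms achieve $3/4$. As $n$ grows, $\alpha_n$ decreases to $(2e-1)/(2e+2)<0.597$, while algorithms achieve $1-1/e>0.632$. The result does not assume individual rationality or nonnegative payments, and the protocol need not compute the payments. It continues to hold if a lie may gain a sufficiently small constant fraction of the bidder's value for all items.

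\begin{result}[\bf Equilibrium beats truthfulness.]
Let $n\ge5$ and let $m$ be large. For every truthful-in-expectation mechanism with $2^{o(m)}$ communication there is an XOS profile on which it obtains less expected welfare than every mixed Nash equilibrium of the simultaneous first-price auction.
\end{result}

The gap we prove is a constant factor. We do not decide whether truthfulness in expectation allows some smaller constant ratio, or whether it allows the ratio $1/2$ for all subadditive valuations.

The proof does not characterize truthful mechanisms or their menus. It exhibits two kinds of dependence that good welfare requires and that cannot coexist. The items form two markets. In the first, values are additive, and two bidders share their items well only if each one's bundle depends on the other's values. In the second, each bidder may use any one of exponentially many sets, and some bidders must make room for the sets that others end up using. We show, roughly, that
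\begin{quote}
if $i$'s bundle in the first market depends on $j$'s values, then $j$'s bundle in the second market cannot depend on the set that $i$ uses.
\end{quote}
The reason is as follows. A small term in $i$'s valuation turns the set he uses into a fingerprint of whatever his first bundle depends on. Bidder $j$ can then choose among exponentially many fingerprints by misreporting a few values, at almost no cost. A truthful mechanism must serve $j$ nearly as well as the best of these lies, and doing so solves set disjointness.

\paragraph{Related Works}
The closest work is that of \citet{AKSW20}, who gave the first communication separation between truthful mechanisms and algorithms in combinatorial auctions. For two XOS bidders they rule out ratios above $3/4-1/240$ for deterministic truthful mechanisms. They also rule out universally truthful mechanisms that reach such a ratio with probability noticeably above $1/2$. Their proof passes to simultaneous protocols through the taxation framework of \citet{Dob16}. It does not bound expected welfare: on the binary XOS valuations they use, a simultaneous protocol achieves $3/4$ in expectation \citep{BMW18}. \citet{RTWZ24} obtained a separation for deterministic mechanisms with three bidders, over an augmented class of valuations. \citet{DRV22} and \citet{Qiu26} proved lower bounds under the stronger requirement that truthful play be dominant in the interactive protocol, for deterministic mechanisms and for some distributions over them.

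On the positive side, the best truthful approximation factor we know of in the literature on XOS bidders is $O(\log\log m)$ \citep{RS26}, improving on \citet{AKS21}. \citet{Dob11} asked whether truthfulness in expectation allows a constant factor with demand queries for submodular bidders. The equilibrium guarantees quoted above are tight for first-price auctions \citep{CKST16}, and \citet{Rou14} showed how communication lower bounds limit the equilibria of all simple auctions.

Several ingredients of our proof are borrowed. Hiding a perfect partition among random ones is the method of \citet{DNS10}. The first market is built on the distribution behind the two-envelope paradox \citep{Broome95}. Lemma~\ref{lem:labels} is an energy-increment argument of the kind used for regularity lemmas \citep{FK99}. Applying truthfulness along a chain of valuations until a bounded quantity stops growing also appears in \citet{DV11}.

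\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:markets} constructs the two markets and the valuations that link them. Section~\ref{sec:dependence} proves that the two kinds of dependence exclude each other, and Section~\ref{sec:welfare} derives the welfare bound. Appendix~\ref{app:discussion} discusses the model and the limits of the result.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Auctions and Mechanisms}

Bidder $i\in[n]$ has a valuation $v_i:2^{[m]}\to\R_+$. An allocation is a tuple $(S_1,\dots,S_n)$ of disjoint bundles, and its welfare is $\sum_i v_i(S_i)$. A \emph{mechanism} assigns to each profile $\vals$ a random allocation $(S_1(\vals),\dots,S_n(\vals))$ and expected payments $p_i(\vals)\in\R$. It has \emph{ratio} $\alpha$ if, on every profile, its expected welfare is at least $\alpha$ times the optimum.

\begin{definition}
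A mechanism is \emph{$\delta$-truthful} if for every profile $\vals$, bidder $i$ and valuation $v_i'$,
\[
 \Ex[v_i(S_i(\vals))]-p_i(\vals)\ \ge\
 \Ex[v_i(S_i(v_i',\vals_{-i}))]-p_i(v_i',\vals_{-i})-\delta\, v_i([m]).
\]
It is \emph{truthful in expectation} if it is $0$-truthful.
\end{definition}

A mechanism has \emph{communication} $C$ if its allocation can be sampled by a randomized blackboard protocol in which bidder $i$ initially knows only $v_i$, and which on every profile writes at most $C$ bits in expectation. Public coins are allowed. The transcript and the public coins determine the allocation.

\subsection{XOS Valuations}

A valuation is \emph{XOS} if it is the maximum of finitely many additive functions with nonnegative coefficients. Sums and maxima of XOS valuations are XOS.

For functions $f,g$ on a set $U$ of items, let $\ip fg_U=\frac1{|U|}\sum_{u\in U}f(u)g(u)$ and $\|f\|_U=\ip ff_U^{1/2}$. We write $\one_S$ for the indicator of a bundle $S$. A \emph{coloring} $\ell$ of $U$ defines an orthogonal projection $\Pi_\ell$, which replaces a function by its average on each color class. The function
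\[
 S\longmapsto\|\Pi_\ell\one_S\|_U
\]
takes values in $[0,1]$ and is XOS. Indeed, it is the maximum of $\ip f{\one_S}_U$ over nonnegative unit vectors $f$ that are constant on color classes, and one maximizer for each $S$ suffices.

\subsection{Set Disjointness}

In promise disjointness, $n$ players hold subsets of $[M]$. Either the sets are pairwise disjoint, or they have one common element and are otherwise pairwise disjoint. Every randomized blackboard protocol that tells the cases apart with error at most $1/3$ uses $\Omega(M/n)$ bits (\citealp{KS92}, for $n=2$; \citealp{Gro09}, in general). We use the following consequence.

\begin{fact}
\label{fact:disj}
Suppose a protocol with expected communication at most $C$ lets one player learn a number $Y\in[0,H]$. Suppose that $\Ex Y\le a$ on all disjoint inputs and $\Ex Y\ge a+\theta$ on all intersecting inputs, where $\theta>0$. Then $C+1=\Omega(\theta^2M/(nH^2))$.
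\end{fact}

To see this, repeat the protocol $O(H^2/\theta^2)$ times, compare the average with $a+\theta/2$, and abort if the communication exceeds a large constant times its expectation bound.

\section{Two Markets}
\label{sec:markets}

Fix $n\ge2$ and $\eps\in(0,1]$, and write $q=q_n$. A \emph{constant} may depend on $n$ and $\eps$ but not on $m$. We assume throughout that $m$ is large, and $o(1)$ refers to $m\to\infty$. The items are divided into an \emph{envelope market} $E$ with $d$ items and a \emph{contention market} $P$ with $m-d$ items. Here $d=\lfloor m/\lambda\rfloor$ for a large constant $\lambda$, fixed in Lemma~\ref{lem:generic}.

\subsection{The Envelope Market}

Let $L=\lceil8/\eps\rceil$. We define a distribution $\mu$ of the value vector $z\in\R_+^n$ of a single item. Choose an ordered pair of distinct bidders uniformly, and choose $h\in\{0,\dots,L-1\}$ with probability proportional to $L^{-h}$. The first bidder has value $bL^h$, the second has value $bL^{h+1}$, and all others have value $0$. The normalizing constant $b$ makes $\Ex[\max_i z_i]=1$. We say that the item \emph{belongs to} the two chosen bidders.

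Let $X$ be the support of $\mu$, and let $G\ge1$ be the largest value that occurs. For $i\ne j$ define
\[
 \bar z_j=\Ex[z_j\mid z_{-j}],
 \qquad
 g_{ij}(z)=\one\{z_i>0\}\,(\bar z_j-z_j).
\]
Then $|g_{ij}|\le G$ and $\Ex[g_{ij}(z)\mid z_{-j}]=0$. Moreover $g_{ij}$ vanishes unless the item belongs to $\{i,j\}$: if it belongs to $i$ and a third bidder, then $z_j=\bar z_j=0$.

The next lemma says that the pair loses about half of the optimum unless $i$'s bundle is correlated with $g_{ij}$.

\begin{lemma}[\textbf{Two envelopes}]
\label{lem:envelope}
An item that belongs to $\{i,j\}$ generates value at most
\[
 z_j+(z_i-\bar z_j)_+ + \one\{i\text{ receives the item}\}\, g_{ij}(z).
\]
Conditioned on the item belonging to $\{i,j\}$, we have $\Ex[z_j+(z_i-\bar z_j)_+]\le\frac12+\frac1L$.
\end{lemma}

\begin{proof}
If $i$ does not receive the item, its value is at most $z_j$. If he does, its value is $z_i=z_j+(z_i-\bar z_j)+g_{ij}(z)$.

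Now condition on the pair. The larger value has mean $1$ and the smaller has mean $1/L$, so $\Ex z_j=\frac12+\frac1{2L}$. Suppose $z_i=bL^h$. If $1\le h\le L-1$, then $z_j$ equals $bL^{h-1}$ or $bL^{h+1}$, with odds $L:1$, and hence $\bar z_j=z_i$. If $h=0$, then $\bar z_j>z_i$. Thus $(z_i-\bar z_j)_+$ is nonzero only when $h=L$. Each of the $L$ possible larger values contributes $1/L$ to the mean of the larger value, and $i$ holds it with probability $1/2$. Hence $\Ex(z_i-\bar z_j)_+\le\frac1{2L}$.
\end{proof}

The items $u\in E$ receive independent value vectors $x(u)\sim\mu$. We write $x_i$ and $g_{ij}(x)$ for the functions $u\mapsto x_i(u)$ and $u\mapsto g_{ij}(x(u))$ on $E$.

We now fix the remaining constants, each in terms of earlier ones:
\begin{gather*}
 V=G+2,\qquad \zeta=\frac{\eps}{60\,n^{n+2}G},\qquad \tau=\frac{\zeta^2}2,\qquad
 R=\Bigl\lceil\frac{2n}{\zeta^2}\Bigr\rceil,\qquad \eta=\frac{\zeta}{2R+3},\\
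 K=\Bigl\lceil\frac{8V}{\eta\zeta^2}\Bigr\rceil,\qquad Q=|X|^K,\qquad
 \gamma=\frac{\eta\zeta}{G},\qquad s=\frac{\eta\zeta^2}8,\qquad \delta=\frac sV.
\end{gather*}
Three further quantities grow exponentially with $d$:
\[
 M=\Bigl\lfloor\exp\Bigl(\frac{\gamma^2\zeta^2d}{4G^2Q}\Bigr)\Bigr\rfloor,\qquad
 N_0=|X|^{(K+1)d},\qquad N=n(R+3)N_0 .
\]
Note that $M\le|X|^d$.

\subsection{The Contention Market}

We call the elements of $[N]$ \emph{indices}. Each index $c$ names a partition $\pi_c:P\to[n]$ of the contention market among the bidders. Let $J_{c,i}=\pi_c^{-1}(i)$. The partitions are fixed once and for all so that distinct indices look independent.

\begin{lemma}[\textbf{Generic partitions}]
\label{lem:generic}
If the constant $\lambda$ is large enough, the partitions can be chosen with the following property. For any $t\le2n$ distinct indices $c_1,\dots,c_t$ and a uniform $u\in P$, the law of $(\pi_{c_1}(u),\dots,\pi_{c_t}(u))$ is within $\ell_1$-distance $\tau$ of the uniform law on $[n]^t$.
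\end{lemma}

\begin{proof}
It suffices to treat $t=2n$. Choose all $\pi_c(u)$ independently and uniformly. By Hoeffding's inequality and a union bound, the probability that some outcome of some tuple has frequency error above $\tau n^{-2n}$ is at most $2(Nn)^{2n}\exp(-2\tau^2n^{-4n}|P|)$. This is less than $1$ for large $\lambda$, since $\log N=O(d)$ and $|P|\ge(\lambda-1)d$.
\end{proof}

We will need valuations that reward a bundle for depending on the partition $\pi_c$ for some $c$ in a given set.

\begin{definition}
\label{def:test}
A \emph{table} is a set $T\subseteq[N]$ of size $N_0$. A \emph{test} for $T$ is a function on $P$ of the form
\[
 \varphi(u)=F(\pi_{c_1}(u),\dots,\pi_{c_n}(u)),
\]
where $c_1,\dots,c_n$ are distinct indices and $F:[n]^n\to[-1,1]$. We require that, for some coordinate $i$, the index $c_i$ lies in $T$ and $F$ averages to zero over coordinate $i$ for every setting of the other coordinates. We call $c_i$ the \emph{pivot}. Define
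\[
 f_T(S)=\max\{\ip\varphi{\one_S}_P:\ \varphi\text{ is a test for }T\}.
\]
\end{definition}

The zero function is a test, so $0\le f_T\le1$. Since $\varphi+1\ge0$, the function $f_T(S)+\ip1{\one_S}_P$ is XOS.

\begin{lemma}[\textbf{No bundle pleases many tables}]
\label{lem:tables}
If $T_1,\dots,T_{R+1}$ are pairwise disjoint tables, then $\frac1{R+1}\sum_tf_{T_t}(S)\le\zeta$ for every bundle $S$.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be a test attaining $f_{T_t}(S)$. The pivots are distinct. If the pivot of $\varphi_t$ is not one of the $n$ indices of $\varphi_{t'}$, then $\varphi_t\varphi_{t'}$ would have mean zero if the partitions involved were exactly independent and uniform. In that case $\ip{\varphi_t}{\varphi_{t'}}_P\le\tau$ by Lemma~\ref{lem:generic}. For each $t'$ there are at most $n$ other cases, and in those the inner product is at most $1$. By Cauchy--Schwarz,
\[
 \frac1{R+1}\sum_tf_{T_t}(S)\le\frac1{R+1}\Bigl\|\sum_t\varphi_t\Bigr\|_P
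 \le\sqrt{\frac n{R+1}+\tau}\le\zeta. \qedhere
\]
\end{proof}

\subsection{Linking the Markets}

For $r\in[K+1]$, a \emph{label of level $r$} is a coloring $\ell:E\to X^r$. Let $\Lambda_r$ be the set of these labels, so that $M\le|\Lambda_r|\le N_0$. Appending the value vector $x(u)$ to the color of each item $u$ turns $\ell\in\Lambda_r$ into a finer coloring $(\ell,x)\in\Lambda_{r+1}$.

The valuation of bidder $i$ is specified by his values $x_i$, a level $r_i$, an injection $\sigma_i:\Lambda_{r_i}\to[N]$, and tables $T_{i,1},\dots,T_{i,R}$. It is
\begin{equation}
\label{eq:valuation}
\begin{split}
 v_i(S)={}&q\,\ip{x_i}{\one_S}_E
 +\max_{\ell\in\Lambda_{r_i}}\Bigl\{\ip{\one_{J_{\sigma_i(\ell),i}}}{\one_S}_P+\eta\,\|\Pi_\ell\one_S\|_E\Bigr\}\\
 &+\eta\Bigl((R+1)\ip1{\one_S}_P+\sum_{t=1}^Rf_{T_{i,t}}(S)\Bigr).
\end{split}
\end{equation}
Thus the bidder is additive in $E$ and may use any one of many sets in $P$. Each set carries a label, and he earns a small bonus when that label describes his bundle in $E$ well.

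Both $v_i$ and $v_i+\eta f_T$, for any further table $T$, are XOS. In either valuation the terms containing $\eta$ sum to at most $\eta(2R+3)=\zeta$. In particular, all valuations that we use take values in $[0,V]$.

\begin{definition}[The base experiment]
\label{def:base}
Draw $x\sim\mu^E$ and independent uniform levels $r_1,\dots,r_n\in[K]$. Draw the injections and tables uniformly, subject to the $n$ ranges and the $nR$ tables being pairwise disjoint. Run the mechanism on the valuations \eqref{eq:valuation}, obtaining $(S_1,\dots,S_n)$. The \emph{active label} $\ell_i$ is the first label, in a fixed order, that attains the maximum in $v_i(S_i)$. The \emph{active index} is $c_i=\sigma_i(\ell_i)$.
\end{definition}

The active indices are distinct. The injections and tables can be read from distinct positions of one uniformly random permutation of $[N]$. We will use the following observation several times:
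\begin{quote}
$(*)$ Any choice of distinct positions that is independent of the permutation yields the same uniform law. In particular, given the levels, the resulting injections and tables are independent of the data used to choose the positions.
\end{quote}

\section{Dependence in Truthful Mechanisms}
\label{sec:dependence}

From now on, fix a $\delta$-truthful mechanism for XOS bidders. On our valuations a lie gains at most $s=\delta V$. Suppose bidder $j$ receives $S$ when he reports $w$ and $S'$ when he reports $w'$, with the other reports fixed. Adding the two truthfulness inequalities gives
\begin{equation}
\label{eq:monotone}
 \Ex[(w-w')(S)]\ \ge\ \Ex[(w-w')(S')]-2s .
\end{equation}

We next define the two kinds of dependence. Both are properties of a single outcome of the base experiment.

\begin{definition}
\label{def:dependence}
For $i\ne j$, bidder $i$ \emph{sees} bidder $j$ if $\|\Pi_{\ell_i}g_{ij}(x)\|_E\ge\zeta$.

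For $a\in[n]^n$, let $y_j(a)$ be the fraction of the cell $\{u\in P:\pi_{c_k}(u)=a_k\text{ for all }k\}$ that lies in $S_j$, or $0$ if the cell is empty. Let $y_j^{(i)}$ be the average of $y_j$ over coordinate $i$. The \emph{influence} of $i$ on $j$ is
\[
 \Delta_{ij}=n^{-n}\sum_{a\in[n]^n}\bigl|y_j(a)-y_j^{(i)}(a)\bigr|\ \in[0,1].
\]
\end{definition}

Tables detect influence. Let $\psi$ be the sign of $y_j-y_j^{(i)}$, let $\psi^{(i)}$ be its average over coordinate $i$, and put $F=(\psi-\psi^{(i)})/2$. The average of $Fy_j$ over $[n]^n$ is $\Delta_{ij}/2$. Using $F$ with the active indices as a test, Lemma~\ref{lem:generic} gives
\begin{equation}
\label{eq:detect}
 c_i\in T\quad\Longrightarrow\quad f_T(S_j)\ge\tfrac12\Delta_{ij}-\tau .
\end{equation}

\subsection{Labels Record the Allocation}

Truthfulness forces the active label to explain the bundle $S_i\cap E$ so well that the whole profile $x$ adds almost nothing. Let
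\[
 \rho_i=\bigl\|\Pi_{(\ell_i,x)}\one_{S_i}-\Pi_{\ell_i}\one_{S_i}\bigr\|_E .
\]

\begin{lemma}[\textbf{Labels record the allocation}]
\label{lem:labels}
In the base experiment, $\Ex\rho_i\le\zeta$ for every $i$. Whenever $i$ does not see $j$, we have $\ip{g_{ij}(x)}{\one_{S_i}}_E\le\zeta+G\rho_i$.
\end{lemma}

\begin{proof}
For $r\in[K+1]$, let $U_r$ be bidder $i$'s expected utility in the experiment with $r_i$ fixed to $r$.

Fix $r\le K$, and draw the valuations with $r_i=r+1$. Define $\sigma_i'(\ell)=\sigma_i((\ell,x))$ for $\ell\in\Lambda_r$. Let $v_i'$ be the valuation obtained from $v_i$ by using level $r$ and injection $\sigma_i'$. By $(*)$, running the mechanism on $(v_i',\vals_{-i})$ is exactly the base experiment conditioned on $r_i=r$. Let $S$ and $\ell$ be $i$'s bundle and active label in that run. The label $(\ell,x)$ of $v_i$ carries the same index as the label $\ell$ of $v_i'$. Therefore
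\[
 v_i(S)-v_i'(S)\ \ge\ \eta\bigl(\|\Pi_{(\ell,x)}\one_S\|_E-\|\Pi_\ell\one_S\|_E\bigr)\ \ge\ \frac\eta2\,\rho_i^2 .
\]
The last step holds because the squares of the two norms differ by $\rho_i^2$, and the norms sum to at most $2$. A bidder with valuation $v_i$ could report $v_i'$, so
\[
 U_{r+1}\ \ge\ U_r+\frac\eta2\,\Ex[\rho_i^2\mid r_i=r]-s .
\]

The law of $\vals_{-i}$ does not depend on $r_i$. Couple the experiments with $r_i=1$ and $r_i=K+1$ so that $\vals_{-i}$ is the same in both. The first type of bidder $i$ could report the second, and their values for any bundle differ by at most $V$. Hence $U_{K+1}\le U_1+V+s$. Summing over $r$ gives $\frac{\eta K}2\Ex\rho_i^2\le V+(K+1)s$, and so
\[
 \Ex\rho_i^2\le\frac{2V}{\eta K}+\frac{4s}\eta\le\zeta^2 .
\]
This proves the first claim.

For the second, write $g=g_{ij}(x)$. This function is constant on the color classes of $(\ell_i,x)$, so
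\[
 \ip g{\one_{S_i}}_E=\ip g{\Pi_{(\ell_i,x)}\one_{S_i}}_E
 \le\ip g{\Pi_{\ell_i}\one_{S_i}}_E+G\rho_i
 \le\|\Pi_{\ell_i}g\|_E+G\rho_i. \qedhere
\]
\end{proof}

\subsection{Labels Identify Small Misreports}

Fix $i\ne j$. A \emph{perturbation} of $x$ is obtained as follows. Independently for each item $u\in E$, with probability $\gamma$, redraw $x_j(u)$ from $\mu$ conditioned on $x_{-j}(u)$. This changes only bidder $j$'s values. It is a reversible Markov step with stationary law $\mu^E$.

Let $x^0\sim\mu^E$, and let $x^1,\dots,x^M$ be perturbations of $x^0$ that are independent given $x^0$. For a label $\ell$, define $\dec(\ell)$ as the least $k\in[M]$ that maximizes $\|\Pi_\ell g_{ij}(x^k)\|_E$.

\begin{lemma}[\textbf{Decoding}]
\label{lem:decode}
Fix $k\in[M]$, a value of $x^k$, and a label $\ell$ of level at most $K$ with $\|\Pi_\ell g_{ij}(x^k)\|_E\ge\zeta$. Then $\Pr[\dec(\ell)\ne k\mid x^k]\le2Q/M$.
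\end{lemma}

\begin{proof}
Write $g=g_{ij}$ and fix $k'\in[M]\setminus\{k\}$. By reversibility, $x^{k'}$ is obtained from $x^k$ by two successive perturbations. Since $\Ex[g(z)\mid z_{-j}]=0$, each perturbation multiplies the expectation of $g$ by $1-\gamma$. Thus, given $x^k$,
\[
 g(x^{k'})=(1-\gamma)^2g(x^k)+w,
\]
where the coordinates $w(u)$ are independent, have mean zero, and each lie in an interval of length $2G$.

The label has at most $Q$ color classes. If $\|\Pi_\ell w\|_E\ge\gamma\zeta$, then some class $B$ satisfies $(\sum_{u\in B}w(u))^2\ge|B|\gamma^2\zeta^2d/Q$. By Hoeffding's inequality, this has probability at most
\[
 2Q\exp\Bigl(-\frac{\gamma^2\zeta^2d}{2G^2Q}\Bigr)\le\frac{2Q}{M^2}.
\]
Otherwise $\|\Pi_\ell g(x^{k'})\|_E<(1-\gamma)\|\Pi_\ell g(x^k)\|_E+\gamma\zeta\le\|\Pi_\ell g(x^k)\|_E$. A union bound over $k'$ completes the proof.
\end{proof}

\subsection{Seeing Excludes Influence}

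The next lemma is the heart of the proof.

\begin{lemma}[\textbf{Seeing excludes influence}]
\label{lem:main}
Suppose the mechanism has communication at most $\sqrt M$. Then in the base experiment, for all $i\ne j$,
\[
 \Ex\bigl[\Delta_{ij}\,\one\{i\text{ sees }j\}\bigr]\le8\zeta .
\]
\end{lemma}

\begin{proof}
Suppose that the expectation exceeds $8\zeta$ for some $i\ne j$. We give a protocol for two-player disjointness in which Alice holds $A\subseteq[M]$ and Bob holds $B\subseteq[M]$. Bob will play bidder $j$, and Alice will play all other bidders.

\emph{The protocol.}
Using public coins, the players draw $x^0,\dots,x^M$ as in Lemma~\ref{lem:decode}, and they draw the levels. From distinct positions of an independent random permutation of $[N]$ they read the following objects:
\begin{itemize}
\item the injections $\sigma_h$ for all $h\ne i$, and all $nR$ tables $T_{h,t}$;
\item three injections $\sigma^0,\sigma^1,\sigma^2:\Lambda_{r_i}\to[N]$;
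\item a set $T^0$ of $N_0-|\Lambda_{r_i}|$ further indices.
\end{itemize}
These use at most $(nR+n+3)N_0\le N$ positions. Alice privately defines
\[
 \sigma_i(\ell)=\begin{cases}\sigma^1(\ell)&\text{if }\dec(\ell)\in A,\\ \sigma^0(\ell)&\text{otherwise.}\end{cases}
\]
Bob privately defines the table
\[
 T=T^0\cup\{\sigma^1(\ell):\dec(\ell)\in B\}\cup\{\sigma^2(\ell):\dec(\ell)\notin B\}.
\]
Let $\vals$ be the profile \eqref{eq:valuation} with envelope values $x^0$. Alice knows $\vals_{-j}$. Bob knows $v_j$, because it does not involve $\sigma_i$. They run the mechanism on $(v_j+\eta f_T,\vals_{-j})$, and Bob computes $Y=f_T(S_j)\in[0,1]$ from his bundle.

\emph{Disjoint inputs.}
If $A\cap B=\emptyset$, then no position is used by both $\sigma_i$ and $T$. By $(*)$, the injections $\sigma_1,\dots,\sigma_n$, the $nR$ tables and $T$ form a uniformly random disjoint family. Their joint law is invariant under permuting the $R+1$ tables $T_{j,1},\dots,T_{j,R},T$. The profile given to the mechanism is unchanged by such a permutation. Therefore $\Ex Y$ equals the expected average of the $R+1$ corresponding functions at $S_j$. Lemma~\ref{lem:tables} gives $\Ex Y\le\zeta$.

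\emph{Intersecting inputs.}
Let $k\in A\cap B$. Let $\vals'$ be the profile \eqref{eq:valuation} with the same levels, injections and $nR$ tables, but with envelope values $x^k$. Then $\vals'_{-j}=\vals_{-j}$. For the analysis only, run the mechanism on $\vals'$ with fresh coins, and let $S_j'$ be $j$'s bundle.

By $(*)$, the levels, the injections $\sigma_1,\dots,\sigma_n$ and the $nR$ tables are independent of $(x^0,\dots,x^M)$. Two things follow. First, the run on $\vals'$ is an exact copy of the base experiment. Second, conditioning on this whole copy affects the law of $(x^0,\dots,x^M)$ only through $x^k$.

Suppose that $i$ sees $j$ in the copy. By Lemma~\ref{lem:decode}, his active label satisfies $\dec(\ell_i)=k$, except with conditional probability $2Q/M$. When it does, his active index is $\sigma^1(\ell_i)$, because $k\in A$. This index lies in $T$, because $k\in B$. By \eqref{eq:detect} and $f_T\ge0$,
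\begin{equation}
\label{eq:lie}
 \Ex f_T(S_j')\ \ge\ \tfrac12\Ex\bigl[\Delta_{ij}\one\{i\text{ sees }j\}\bigr]-\tau-\frac QM
 \ \ge\ 4\zeta-\tau-\frac QM .
\end{equation}

Now fix the public coins used to build the valuations, and apply \eqref{eq:monotone} with $w=v_j+\eta f_T$ and $w'=v_j'$. We have
\[
 (w-w')(S)=\eta f_T(S)+q\,\ip{x_j^0-x_j^k}{\one_S}_E .
\]
The last term varies between any two bundles by at most $\ip{|x_j^0-x_j^k|}1_E$, whose expectation is at most $\gamma G=\eta\zeta$. Averaging over the coins and using \eqref{eq:lie},
\[
 \Ex Y\ \ge\ \Ex f_T(S_j')-\zeta-\frac{2s}\eta
 \ \ge\ 3\zeta-\frac34\zeta^2-\frac QM\ \ge\ 2\zeta .
\]

The two cases differ by at least $\zeta$. Fact~\ref{fact:disj} now gives $\sqrt M+1=\Omega(\zeta^2M)$, which is false for large $m$.
\end{proof}

\section{The Welfare of Truthful Mechanisms}
\label{sec:welfare}

Call a pair of bidders \emph{mutual} if each sees the other. Pairs that are not mutual lose welfare in the envelope market, and mutual pairs lose welfare in the contention market. The weight $q$ in \eqref{eq:valuation} balances the two losses.

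\begin{lemma}[\textbf{Welfare in the base experiment}]
\label{lem:welfare}
If the mechanism has communication at most $\sqrt M$, its expected welfare in the base experiment is at most $1-\frac q2+\frac\eps2$.
\end{lemma}

\begin{proof}
Fix an outcome, and let $\beta$ be the fraction of the $\binom n2$ pairs that are not mutual. The welfare is at most $qW_E+W_P+n\zeta$, where
\[
 W_E=\sum_i\ip{x_i}{\one_{S_i}}_E,\qquad
 W_P=\sum_i\ip{\one_{J_{c_i,i}}}{\one_{S_i}}_P .
\]

\emph{The envelope market.}
For an item belonging to a mutual pair, bound its value by $\max_i x_i(u)$. For any other pair, name its members so that $i$ does not see $j$, and apply Lemma~\ref{lem:envelope} to its items. The terms involving $g_{ij}$ add up to $\ip{g_{ij}(x)}{\one_{S_i}}_E$, which is at most $\zeta+G\rho_i$ by Lemma~\ref{lem:labels}.

The remaining terms are averages over $E$ of bounded functions of $x(u)$, taken from a fixed list of $O(n^2)$ functions. Let $\xi$ be the sum, over the whole list, of the absolute deviations of these averages from their means. Then $\Ex\xi=O(n^2G/\sqrt d)=o(1)$. An item belongs to each pair with the same probability, so
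\begin{equation}
\label{eq:WE}
 W_E\ \le\ 1-\frac\beta2+\frac1L+n^2\zeta+nG\sum_i\rho_i+\xi .
\end{equation}

\emph{The contention market.}
Let $a$ be uniform in $[n]^n$, and let $D(a)=\{i:a_i=i\}$ be the set of bidders whose active sets contain the cell $a$. By Lemma~\ref{lem:generic},
\[
 W_P\le\Ex_a\Bigl[\sum_{i\in D(a)}y_i(a)\Bigr]+n\tau .
\]
Let $t_i=\Ex_a[y_i(a)\mid D(a)=\{i\}]$, and let $\bar t$ be the average of $t_1,\dots,t_n$. The set $D(a)$ is empty with probability $q$, and it is a singleton with probability $q/(1-1/n)\le1$. Since $\sum_iy_i(a)\le1$,
\begin{equation}
\label{eq:WP1}
 W_P\ \le\ 1-q-\frac q{1-1/n}\,(1-\bar t)+n\tau .
\end{equation}

We bound $\bar t$ using $\Delta=\sum_{i\ne j}\Delta_{ij}\one\{i\text{ sees }j\}$. Let $I$ be a set of bidders in which every pair is mutual. Draw $a$ conditioned on $D(a)=\emptyset$. For a set $I'$ of bidders, let $a^{I'}$ be obtained from $a$ by setting $a_k=k$ for all $k\in I'$. Then $t_j=\Ex\,y_j(a^{\{j\}})$. Changing coordinate $i$ changes $y_j$ by at most $n^n\Delta_{ij}$, so for $j\in I$,
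\[
 y_j(a^{\{j\}})\le y_j(a^I)+n^n\sum_{i\in I\setminus\{j\}}\Delta_{ij}.
\]
Summing over $j\in I$ and taking expectations gives $\sum_{j\in I}t_j\le1+n^n\Delta$.

We choose $I$ as in the Caro--Wei proof of Tur\'an's theorem \citep[see][]{AS16}. Let $k_i$ be the number of other bidders with whom $i$ is not mutual. Order the bidders at random, and let $I$ consist of those $i$ who precede all $k_i$ of them. Every pair in $I$ is mutual, and $\Pr[i\in I]=1/(1+k_i)$. Hence
\[
 \sum_i\frac{t_i}{1+k_i}\le1+n^n\Delta .
\]
Since $t_i\le1$, the arithmetic-geometric mean inequality gives
\[
 t_i\le\sqrt{t_i}\le\frac12\Bigl(\frac{1+k_i}n+\frac{nt_i}{1+k_i}\Bigr).
\]
The average of the $k_i$ is $(n-1)\beta$. Averaging over $i$, we obtain $\bar t\le1-\frac12(1-\frac1n)(1-\beta)+n^n\Delta$. With \eqref{eq:WP1} this yields
\begin{equation}
\label{eq:WP2}
 W_P\ \le\ 1-q-\frac q2(1-\beta)+n^n\Delta+n\tau .
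\end{equation}

\emph{Combining the markets.}
Add $q$ times \eqref{eq:WE} to \eqref{eq:WP2}. The terms in $\beta$ cancel, and the main terms sum to $1-q/2$. We have $\Ex\rho_i\le\zeta$ by Lemma~\ref{lem:labels} and $\Ex\Delta\le8n^2\zeta$ by Lemma~\ref{lem:main}. The expected welfare is therefore at most
\[
 1-\frac q2+\frac1L+12\,n^{n+2}G\zeta+o(1)
 \ \le\ 1-\frac q2+\frac\eps8+\frac\eps5+o(1)
 \ \le\ 1-\frac q2+\frac\eps2 . \qedhere
\]
\end{proof}

It remains to hide an allocation of expected welfare $1+q$ where the mechanism cannot find it.

\begin{theorem}
\label{thm:main}
For every $n\ge2$ and $\eps\in(0,1]$ there are $\delta,\kappa>0$ such that the following holds for all sufficiently large $m$. Every $\delta$-truthful mechanism for $n$ XOS bidders and $m$ items with ratio $\alpha_n+\eps$ has communication at least $2^{\kappa m}$.
\end{theorem}

\begin{proof}
Take $\delta$ as in Section~\ref{sec:markets}. Since $\sqrt M=2^{\Omega(m)}$, it suffices to rule out communication at most $\sqrt M$. Given such a mechanism, we solve $n$-player promise disjointness on inputs $A_1,\dots,A_n\subseteq[M]$.

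For every level $r$, fix $M$ distinct labels $\ell^{r,1},\dots,\ell^{r,M}\in\Lambda_r$. The players publicly draw the data of the base experiment. They read $M$ additional indices $c^1,\dots,c^M$ from unused positions of the random permutation. For each $k\in A_i$, player $i$ privately replaces $\sigma_i(\ell^{r_i,k})$ by $c^k$. They run the mechanism on the resulting valuations. Each player then announces his value for his bundle to within $\eps/(8n)$, which takes a constant number of bits. Let $Y\in[0,nV]$ be the sum of the announcements.

If the inputs are pairwise disjoint, no position is used twice. By $(*)$, the run is the base experiment, and Lemma~\ref{lem:welfare} gives $\Ex Y\le1-\frac q2+\frac{5\eps}8$.

If $k$ lies in every $A_i$, then every bidder has a label with index $c^k$. Give bidder $i$ the set $J_{c^k,i}$, and give each envelope item to the bidder who values it most. The sets $J_{c^k,i}$ partition $P$, so this allocation has expected welfare at least $1+q$. Since $\alpha_n(1+q)=1-\frac q2$, the ratio of the mechanism gives
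\[
 \Ex Y\ \ge\ (\alpha_n+\eps)(1+q)-\frac\eps8\ \ge\ 1-\frac q2+\frac{7\eps}8 .
\]

The two cases differ by at least $\eps/4$. Fact~\ref{fact:disj} gives $\sqrt M+O(1)=\Omega(M)$, a contradiction.
\end{proof}

\begin{corollary}
\label{cor:main}
There is an absolute constant $\kappa>0$ such that the following holds for all sufficiently large $m$. Consider any truthful-in-expectation mechanism for $n$ XOS bidders with communication less than $2^{\kappa m}$.
\begin{enumerate}
\item If $n\ge50$, its ratio is less than $3/5$.
\item If $n\ge5$, there is a profile on which its expected welfare is less than that of every mixed Nash equilibrium of the simultaneous first-price auction.
\end{enumerate}
\end{corollary}

\begin{proof}
Additional bidders can be given the zero valuation, so it suffices to treat $n=50$ and $n=5$. We have $q_{50}>0.364>4/11$, which gives $\alpha_{50}<3/5$. We also have $\alpha_5<0.630<1-1/e$. Apply Theorem~\ref{thm:main} with a small enough $\eps$. For the second part, every mixed Nash equilibrium of the simultaneous first-price auction with XOS bidders has expected welfare at least $1-1/e$ times the optimum \citep{ST13}.
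\end{proof}

\appendix

\section{The Model and the Limits of the Result: a Discussion}
\label{app:discussion}

\paragraph{Interactive mechanisms.}
The only deviation we use is to follow the protocol as a different valuation would. Theorem~\ref{thm:main} therefore covers every interactive mechanism in which honest play is an ex-post Nash equilibrium for risk-neutral bidders. This includes universally truthful mechanisms and mechanisms that are maximal in a distributional range. Private channels do not help, since their messages can be written on the blackboard in our simulations.

\paragraph{Precision and queries.}
The valuations \eqref{eq:valuation} may take irrational values, but this plays no role. Suppose a $(\delta/2)$-truthful mechanism is defined only on XOS valuations whose coefficients are multiples of $m^{-2}$. Fix a representation of each valuation, and round its coefficients down before running the mechanism. Every value changes by at most $1/m$. On our valuations a lie then gains at most $s/2+2/m\le s$, and the welfare guarantee suffers by at most $n/m$. The proof is unaffected. Answers to value and demand queries now have polynomial length, so the theorem also gives a $2^{\Omega(m)}$ lower bound on the number of such queries.

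\paragraph{The comparison with equilibria.}
Corollary~\ref{cor:main} compares two prior-free designs by their welfare guarantees. The guarantee of the simultaneous auction assumes that the bidders reach an equilibrium. Equilibria may require discretized bids in order to exist \citep{FFGL13}, and they can be hard to compute \citep{CP14}. The first part of the corollary, and the separation from algorithms, do not involve equilibria.

\paragraph{What remains open.}
Subadditive valuations include XOS valuations, but our bound is above $1/2$, so it adds nothing for the larger class as a whole. Our valuations are also not submodular in general. Separations for these two classes would need new ideas. Finally, we do not know the best truthful-in-expectation ratio for XOS bidders, or whether it is bounded away from zero.

\end{document}
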